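\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conventions}{Conventions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Mbar}{\overline{M}}
\numberwithin{equation}{section}

\begin{document}

\title[Flops resolved by one blow-up]{Flops resolved by one blow-up:\\ Quantum corrections and integral structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

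\begin{abstract}
Lee, Lin and Wang computed the quantum corrections of an ordinary flop from Chern classes and showed that they repair the cup product. We treat flops resolved by one smooth blow-up on each side, over an arbitrary smooth base, under a numerical condition satisfied by all known examples.

We first determine all genus zero extremal invariants by a recursion in Chern classes. We then prove that analytic continuation identifies the \emph{Gamma-integral structures} of the two corrected rings, through an isometry of topological $K$-groups. No mirror or derived equivalence is used. Integrality comes from a maximum principle for Stokes filtrations.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Background review}

Let $f:X\dashrightarrow X'$ be a flop of complex projective manifolds, with crepant contractions $\psi:X\to\bar X$ and $\psi':X'\to\bar X$ onto a projective variety. The two cup products usually differ. For an \emph{ordinary} flop over a smooth base, Lee, Lin and Wang \cite[Theorems 0.1 and 0.2]{LLW1} proved two things. The three-point functions of the extremal ray are given by a recursion in Chern classes, and after analytic continuation they make up the difference between the cup products. The invariance was extended to all curve classes in \cite{LLW2,LLQW}.

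Quantum cohomology also carries a lattice. Let $h$ be a $\psi$-ample class and put
\begin{equation}\label{e:L}
L_X(a)=a+\sum_{\beta\ne0,\ \psi_*\beta=0}q^{(h.\beta)}\,
\ev_{1*}\Big(\frac{\ev_2^*a}{z-\psi_1}\cap[\Mbar_{0,2}(X,\beta)]^{vir}\Big).
\end{equation}
Then $\cJ_X=q^{h/z}L_X$ satisfies $zq\partial_q\cJ_X=\cJ_X\circ(h*)$, where $*$ is the product corrected by the extremal ray. Let $\Gamma_X=\prod\Gamma(1+x_l)$, where the $x_l$ are the Chern roots of $T_X$. Let $K(X)\subset H(X)$ be the image of topological $K^0$ under $(2\pi\ii)^{\deg}\ch$. The \emph{Gamma-integral structure} \cite{Ir1,KKP} is the lattice of flat sections
\[
\cJ_X^{-1}\Psi_X(V),\qquad \Psi_X=z^{-\deg}z^{c_1(X)}\Gamma_X,\qquad V\in K(X).
\]
Iritani \cite{Ir2} conjectured that continuation across a crepant transformation preserves this lattice.

This is known for toric wall-crossings and complete intersections in them \cite{BH,CIJ}, for local Grassmann flops \cite{PSW}, and for ordinary flops over a point \cite{CT}. Standard flips are treated in \cite{SS}. These proofs rest on explicit hypergeometric solutions. The blow-up theorem of \cite{Ir3} compares quantum connections much more generally, but it is formal and does not compare the lattices.

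\subsection{Outline of the contents}

We extend both results of \cite{LLW1} to a class of flops for which no hypergeometric solution is given in advance, and we prove the invariance of the lattice for this class.

\begin{conventions}
$H$ denotes even cohomology with complex coefficients, and degrees are complex degrees. We write $a^\vee=(-1)^{\deg}a$. The Euler form
\[
\chi(V,V')=(2\pi\ii)^{-\dim X}\int_X V^\vee V'e^{\pi\ii c_1(X)}\Gamma_X\Gamma_X^\vee
\]
is integral and unimodular on $K(X)$. Exponents of $q$ lie in $\frac1b\Z$ for a fixed $b$. A series or polynomial in $q$ means one in $q^{1/b}$, and a branch of $\log q$ is always understood. Completions are taken in the graded sense, with $\deg q=0$ and $\deg z=1$. Obvious pull-backs are omitted.
\end{conventions}

\subsubsection{Roof flops}

\begin{definition}
We call $f$ a \emph{roof flop} if the following hold.
\begin{itemize}
\item[(i)] The exceptional loci $Z\subset X$ and $Z'\subset X'$ are smooth and connected, of codimension $m\ge2$, and $f$ identifies their blow-ups $Y=\mathrm{Bl}_ZX=\mathrm{Bl}_{Z'}X'$.
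\item[(ii)] $Z$ and $Z'$ are smooth over their common image $S\subset\bar X$, which is smooth, and the fibers have Picard number one.
\end{itemize}
\end{definition}

Maps as in (i) are the simple $K$-equivalences of Kanemitsu \cite{Ka}, who shows that they always carry fibrations as in (ii). The exceptional divisor $E\subset Y$, called the \emph{roof}, has two $P^{m-1}$-bundle structures $p:E\to Z$ and $p':E\to Z'$. Let $\ell$ be a line in a fiber of $p'$, and $\ell'$ a line in a fiber of $p$. Put
\[
\nu=(c_1(Z).p_*\ell),\qquad \nu'=(c_1(Z').p'_*\ell').
\]
We say that $f$ is \emph{of finite type} if
\begin{equation}\label{e:ft}
\frac1\nu+\frac1{\nu'}>\frac1m .
\end{equation}
Equivalently, the ``Cartan matrix'' of degrees of $T_{E/Z}$, $T_{E/Z'}$ on $\ell'$, $\ell$ has positive determinant. All eight known types of roofs \cite{Ka} satisfy \eqref{e:ft}:
\[
\begin{array}{c|c||c|c}
\text{type}&(\nu,\nu')&\text{type}&(\nu,\nu')\\ \hline
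A_{m-1}\times A_{m-1}&(m,m)&D_m&(2m-2,2m-2)\\
A^M_m&(m+1,m+1)&F_4\ (m=3)&(5,7)\\
A^G_{2m-2}&(2m-1,2m-1)&G_2\ (m=2)&(3,5)\\
C_{3m/2-1}&(2m,2m-1)&G_2^\dagger\ (m=3)&(5,5)
\end{array}
\]
The first type gives the ordinary flops and the second the twisted Mukai flops. The list is complete for $\dim X\le8$ \cite{Ka}. Our proofs use only \eqref{e:ft}.

\subsubsection{Quantum corrections from Chern classes}

Let $N=N_{Z/X}$ have Chern roots $n_1,\dots,n_m$. Put $e(\lambda)=\prod(\lambda+n_l)$ and $\xi=-E|_E$, so that $H(E)=H(Z)[\xi]/e(\xi)$. For $c\ge1$ and $\gamma\in H(E)$ define
\[
T_c(\gamma)=\bigg[\,p_*\frac{\gamma}{(\mu-\xi+cz)\prod_{l=1}^{c-1}e(\xi-lz)}\bigg]_{\mu=\xi}.
\]
Here we expand in $z^{-1}$, push forward, and then substitute for $\mu$. Define $T'_c$ in the same way from $Z'$. For a class $\beta$ in the fibers of $E\to S$, let $J_\beta$ be the coefficient of the small $J$-function of $E$. Thus $J_0=1$, and $J_\beta=0$ if $\beta$ is not effective.

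\begin{theorem}[Quantum corrections]\label{t:rec}
For every roof flop,
\begin{align*}
J_\beta&=\sum\nolimits_{c\ge1}T_c(J_{\beta-c\ell'})&&\text{if }(c_1(T_{E/Z}).\beta)>0,\\
J_\beta&=\sum\nolimits_{c\ge1}T'_c(J_{\beta-c\ell})&&\text{if }(c_1(T_{E/Z'}).\beta)>0.
\end{align*}
If $f$ is of finite type, these formulas determine every $J_\beta$, and hence the extremal $J$-function of $X$ by \eqref{e:JX}. Moreover, each genus zero extremal invariant of $X$ or $X'$ is determined by a finite recursion from the cohomology rings of $Z,Z',E$, the Chern classes of $N,N'$, and the restrictions of its insertions.
\end{theorem}

For homogeneous roofs over a point, $J_\beta$ is also determined by Kim's Toda equations \cite{Kim}. Strangeway \cite{St} used the two contractions of certain Fano bundles to reconstruct their quantum cohomology.

\subsubsection{Invariance of the integral structure}

Normalize $h\in H^2(X,\Q)$ by $(h.p_*\ell)=1$. Let $h'$ be minus its proper transform, and let $q'=q^{-1}$ be the variable for $X'$.

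\begin{theorem}[Integral invariance]\label{t:main}
Let $f$ be a roof flop of finite type. There is a finite set $\Sigma\subset\C^\times$ such that the following holds for every path in $\C^\times\setminus\Sigma$ from near $0$ to near $\infty$.

The product $*$ and the operator $\cJ_X$ converge near $q=0$ and continue meromorphically along the path. There is an isomorphism of lattices
\[
\Phi:K(X)\longrightarrow K(X'),
\]
preserving the Euler forms, such that
\[
\Theta=\cJ_{X'}^{-1}\,\Psi_{X'}\,\Phi\,\Psi_X^{-1}\,\cJ_X
\]
and its inverse are polynomial in $z$. The map $\Theta|_{z=0}$ is an isomorphism of the corrected rings and preserves the Poincar\'e pairings.
\end{theorem}

So $\Theta$ identifies the quantum connections and carries one Gamma lattice onto the other. The main point is the integrality of $\Phi$. For an ordinary flop, $\Theta$ is the graph closure correspondence of \cite{LLW1} (Remark~\ref{r:ord}).

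\subsubsection{A maximum principle for Stokes filtrations}

In \S\ref{s:red} we use the Fourier transform of Iritani and Koto to express both extremal theories through the quantum connection of $E$ over $S$. The recursion follows by interpolation in \S\ref{s:rec}.

The connection of $E$ has an irregular singularity. In \S\ref{s:stokes} we show that its Stokes decompositions are defined over $K(E)$; the rational form of this property is predicted in \cite{KKP}. We measure the failure of rationality, and then of integrality, by plurisubharmonic functions. The two bundle structures bound these functions in two directions, and \eqref{e:ft} forces them to vanish. In \S\ref{s:cont} a Mellin transform carries the result back to $X$ and $X'$.

Growth rates are viewed as maps to a building in \cite{KNPS}, and the subharmonicity of distances between such maps is familiar from \cite{GS}. We borrow these ideas but need no results from those papers.

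\begin{remark}
We do not prove Iritani's conjecture for arbitrary flops, and we do not know whether \eqref{e:ft} holds for every roof. Like Theorems 0.1 and 0.2 of \cite{LLW1}, our results concern the extremal ray in genus zero. We do not claim that $\Phi$ lifts to a derived equivalence.
\end{remark}

\section{Reduction to the roof}\label{s:red}

\subsection{Cohomology of the blow-up}

Write $\phi:Y\to X$, $\phi':Y\to X'$, $\iota:Z\to X$ and $j:E\to Y$. Intersecting with $\ell$ gives $\phi^*h+\phi'^*h'=-E$. Hence $h+h'=\xi$ on $E$ and $(h'.\ell')=1$.

Let $\lambda$, of degree one, be the equivariant parameter for the scaling action on $N$. Consider the ring
\[
\mathcal B=\{(\alpha,u)\in H(Y)\times H(Z)[[\lambda]]:\ \alpha|_E=u(\xi)\}.
\]
Let $\partial u\in H(E)$ be the value of $(u(\lambda)-u(0))/\lambda$ at $\lambda=\xi$. Put
\[
\Gamma_\circ=\Gamma_Y/\Gamma(1+E),\qquad \Gamma_N=\Gamma_Z\prod\Gamma(1+\lambda+n_l).
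\]

\begin{lemma}\label{l:rho}
The formula $\phi^*\rho(\alpha,u)=\alpha+j_*\partial u$ defines a graded ring homomorphism $\rho:\mathcal B\to H(X)$ with the following properties.
\begin{itemize}
\item[(a)] $\rho(\phi^*a,a|_Z)=a$, $\ \rho(\alpha,u)|_Z=u(0)$ and $\rho(0,e(\lambda)v)=\iota_*v(0)$.
\item[(b)] The kernel consists of the pairs $(-j_*v(\xi),\lambda v)$.
\item[(c)] $\rho(\Gamma_\circ,\Gamma_N)=\Gamma_X$.
\item[(d)] Put $y=e^{2\pi\ii\lambda}$. If $\alpha\in K(Y)$ and $u\in K(Z)[y^{\pm1}]$, then $\rho(\alpha,u)\in K(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
The class $\alpha+j_*\partial u$ restricts to $p^*u(0)$ on $E$. By the blow-up formula for $H(Y)$ it comes from a unique class on $X$. Multiplicativity follows from $\partial(uv)=u(\xi)\partial v+v(0)\partial u$. The last identity in (a) is the excess intersection formula, since $\partial e=c_{m-1}(p^*N/\mathscr O(-1))$. The rest of (a), and (b), are immediate.

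Riemann--Roch gives $\ch(j_!W)=j_*(\ch(W)(e^\xi-1)/\xi)$. Since
\[
\phi^*T_X=T_Y-\mathscr O(E)+1+j_!p^*N
\]
in $K$-theory, we get $\rho(\ch T_Y-e^E+1,\ \ch T_Z+e^\lambda\ch N)=\ch T_X$. This implies (c), because $\rho$ is a graded ring homomorphism.

For (d), write $u-u|_{y=1}=(y-1)W$. Then $j_*\partial u$ is the class of $j_!W(\xi)$, so $\phi^*\rho(\alpha,u)\in K(Y)$. Now apply $\phi_!$.
\end{proof}

\subsection{The Fourier transform}

On $Z$, $N$ and $E$ we use only curves in the fibers over $S$. Such a class on $E$ is $\beta=d\ell+d'\ell'$ with $d,d'\ge0$. We give it the monomial $q^dt^k$, where $k=d+d'=(\xi.\beta)\in\Z$. Since $(c_1(E).\beta)=mk$, we set $\deg t=m$. The quantum product of $E$ is then polynomial in $q$ and $t$. The variables on the other side are
\[
q'=q^{-1},\qquad t'=qt .
\]

The bundle $N^\vee$ is ample over $S$. So the nonconstant stable maps to $X$ or $N$ under consideration are those to $Z$, with an obstruction bundle $\mathrm{Ob}$ of rank $\nu d-m$. The equivariant analogue of \eqref{e:L} is
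\begin{equation}\label{e:LN}
L_N(u)=u+e(\lambda)\sum_{d>0}q^d\,\ev_{1*}\Big(\frac{\ev_2^*u}{z-\psi_1}\,
\mathrm{eu}_\lambda(\mathrm{Ob})\cap[\Mbar_{0,2}(Z,d)]^{vir}\Big).
\end{equation}
For $u\in H(Z)$, the coefficient of $q^d$ has degree at most $\nu d$ in $\lambda$. The formula for $L_X$ is obtained by replacing the factor $e(\lambda)$ with $\iota_*$ and setting $\lambda=0$. Both remarks apply with more marked points as well.

For $u$ polynomial in $\lambda$ define
\[
\F(u)=\sum_{k\ge0}t^k\frac{u(\xi+kz)}{\prod_{l=1}^k e(\xi+lz)} .
\]
Then
\begin{equation}\label{e:shift}
\F\big(e(\lambda)u(\lambda-z)\big)=t\,\F(u).
\end{equation}
Over $\C[z^{\pm1}]$, the kernel of $\F$ modulo $t^k$ is generated by the monic polynomial
\[
e_k(\lambda)=\prod\nolimits_{l=0}^{k-1}e(\lambda-lz).
\]
In particular $\F$ is injective.

Let $J_N(\tau)=1+\tau/z+O(z^{-2})$ be the equivariant $J$-function at a formal point $\tau\in H(Z)[\lambda]$. Let $L_E(\hat\tau)$ be the analogue of \eqref{e:L} for $E$, with additional insertions $\hat\tau$. We use the following mirror theorem.

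\begin{theorem}[\cite{IK,GYY}]\label{t:IK}
The series $z\F(J_N(\tau))$ lies on the Givental cone of $E$. That is,
\[
\F(J_N(\tau))=L_E(\hat\tau)\,v
\]
for some $\hat\tau\in H(E)[[q,t,\tau]]$ and $v\in H(E)[z][[q,t,\tau]]$ with constant terms $0$ and $1$.
\end{theorem}

Iritani and Koto prove this when $N^\vee$ is globally generated. The general case follows from the reduction theorem of Gu, Yu and Yu for highest and lowest $\C^\times$-quotients. One applies it to $P(N\oplus\mathscr O)$, whose quotient is $E$. One then discards the classes of positive degree on the divisor at infinity, which is nef over $S$.

\begin{proposition}\label{p:R}
There is a graded $\C[z][[q]]$-linear isomorphism
\[
R:H(E)[t,z][[q]]\longrightarrow H(Z)[\lambda,z][[q]]
\]
such that $I=L_NR$ satisfies $\F I=L_E$. It has the following properties.
\begin{itemize}
\item[(a)] $R(1)=1$, and $R(a)=a$ at $q=0$ for $a\in H(Z)$.
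\item[(b)] $R(\gamma)(\xi)=I(\gamma)(\xi)=\gamma|_{t=0}$ and $I(t\gamma)(\lambda)=e(\lambda)I(\gamma)(\lambda-z)$.
\item[(c)] $R|_{z=0}$ is an isomorphism of quantum rings, with $h\mapsto h$ and $\xi\mapsto\lambda$.
\end{itemize}
\end{proposition}

\begin{proof}
The coefficient of $t^0$ in $\F(J_N(0))$ is $1$, by \eqref{e:LN}. For $k\ge1$, the coefficient of $t^k$ has degree $-mk\le-2$. So $\F(J_N(0))=1+O(z^{-2})$, which forces $\hat\tau=0$ and $v=1$ at $\tau=0$.

Differentiating once at $\tau=0$ gives
\[
\F L_N=L_EP,\qquad P(u)=\partial_u\hat\tau+z\partial_uv .
\]
Differentiating twice gives $P(u_1*u_2)\equiv P(u_1)*P(u_2)$ modulo $z$. The map $P$ is graded and $P(1)=1$.

For $a\in H(Z)$ and $l<m$ we have $\F(a\lambda^l)=a\xi^l+O(z^{-1})$. Hence $P(a\lambda^l)=a\xi^l$ at $q=0$. By \eqref{e:shift}, $P$ is bijective at $q=0$, and so it is bijective. Put $R=P^{-1}$.

The first part of (b) is the equation $\F I=L_E$ at $t=0$, together with \eqref{e:LN}. The second follows from \eqref{e:shift}. Since $m\ge2$, part (b) determines $R(h)$ and $R(\xi)$.
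\end{proof}

\subsection{A ring common to both sides}

Put
\[
\mathcal A=\{(\alpha,\gamma)\in H(Y)\times H(E)[t]:\ \alpha|_E=\gamma|_{t=0}\}\otimes\C[q^{\pm1}].
\]
We use the cup product on $Y$ and the quantum product on $E$. Since $t'=qt$, the same ring arises from $X'$. Define
\[
R_X(\alpha,\gamma)=\rho(\alpha,R\gamma),\qquad I_X(\alpha,\gamma)=\rho(\alpha,I\gamma).
\]
By Lemma~\ref{l:rho}(a) and the remarks after \eqref{e:LN},
\begin{equation}\label{e:IX}
I_X=L_XR_X,
\end{equation}
and $R_X|_{z=0}$ is a ring homomorphism to $(H(X),*)$. These maps are linear over $H(\bar X)$. The map $s(a)=(\phi^*a,\phi^*a|_E)$ satisfies $R_Xs=\mathrm{id}$ at $q=0$.

\section{Quantum corrections from Chern classes}\label{s:rec}

In this section we prove Theorem~\ref{t:rec}.

\subsection{Interpolation}

Write $J_{d,k}$ for $J_\beta$, and let $J_{N,d}(\lambda)$ be the coefficient of $q^d$ in $J_N(0)$. Since $R(1)=1$,
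\[
J_{d,k}=\frac{J_{N,d}(\xi+kz)}{e_k(\xi+kz)} .
\]
We have $(c_1(T_{E/Z}).\beta)=mk-\nu d$. If this is positive, then $J_{N,d}/e_k$ vanishes at $\lambda=\infty$, so it is the sum of its polar parts. Using $\operatorname{Res}_{\mu=0}g(\mu)/e(\mu)=p_*g(\xi)$, we find
\begin{equation}\label{e:lag}
\frac{J_{N,d}(\lambda)}{e_k(\lambda)}=\sum_{a=0}^{k-1}
p_*\frac{J_{d,a}}{(\lambda-\xi-az)\prod_{l=1}^{k-1-a}e(\xi-lz)} .
\end{equation}
Substitute $\lambda=\xi+kz$ after the push-forward and put $c=k-a$. This gives the first recursion, and the second follows by symmetry.

For $d>0$ the term with $a=0$ vanishes. Dividing $J_{N,d}$ by $e(\lambda)$ and setting $\lambda=0$, we obtain the coefficient of $q^d$ in $L_X(1)$:
\begin{equation}\label{e:JX}
J_{X,d}=-\iota_*\bigg(\prod_{l=1}^{k-1}e(-lz)\sum_{a=1}^{k-1}
p_*\frac{J_{d,a}}{(\xi+az)\prod_{l=1}^{k-1-a}e(\xi-lz)}\bigg),
\qquad mk>\nu d .
\end{equation}
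Finally,
\begin{equation}\label{e:cover}
\nu'(c_1(T_{E/Z}).\beta)+\nu(c_1(T_{E/Z'}).\beta)=(m\nu+m\nu'-\nu\nu')\,k .
\end{equation}
So under \eqref{e:ft}, one of the two recursions applies to each nonzero effective class. Both lower $k$.

\subsection{Arbitrary insertions}

Suppose the genus zero theory of $E$ is known modulo $t^k$. For $k=1$ it is classical. We claim that this determines $J_N(\tau)$, for $\tau\in H(Z)$, in all degrees $d<mk/\nu$.

We use induction on $d$ and on the order in $\tau$. A coefficient with $d>0$ is $O(z^{-2})$ and has degree less than $mk$ in $\lambda$. Suppose two such values are compatible with Theorem~\ref{t:IK} modulo $t^k$, and let $u$ be their difference. Then $z\F(u)$ lies, modulo $t^k$, in the tangent space of the cone at $q=\tau=0$. By Proposition~\ref{p:R}, this space is $\F(H(Z)[\lambda,z])$.

So $zu$ is congruent modulo $e_k$ to a polynomial in $\lambda$ and $z$. It is the remainder of that polynomial on division by $e_k$, and hence is polynomial in $z$. Thus $u=0$, which proves the claim.

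By linearity over $\C[\lambda]$, we now know $J_N(\tau)$ in the same degrees for all $\tau\in H(Z)[\lambda]$. Restrict $\tau$ to have degree less than $m$ in $\lambda$. Then $\tau\mapsto\hat\tau$ is invertible, since $\hat\tau=\tau(\xi)$ at $q=t=0$. Birkhoff factorization of the matrix $z\partial_\tau\F(J_N(\tau))$ gives $L_E(\hat\tau)$.

This determines all invariants of $E$ with $d<mk/\nu$. The same holds on the side of $Z'$. By \eqref{e:cover}, the theory of $E$ is then known modulo $t^{k+1}$. The extremal invariants of $X$ are those of $N$ at $\lambda=0$, so Theorem~\ref{t:rec} is proved. \qed

\section{Stokes decompositions on the roof}\label{s:stokes}

\subsection{Growth of flat sections}

From now until \S\ref{s:end} we set $z=-1$. Let $x=(\log q,\log t)\in\C^2$. For $V\in H(E)$ define the covector
\[
\Pi_V(x)(\gamma)=\int_EV\,\Gamma_E\,q^{-h}t^{-\xi}L_E(\gamma),\qquad\gamma\in H(E).
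\]
These are all the solutions of
\[
q\partial_q\Pi=-\Pi\circ(h*),\qquad t\partial_t\Pi=-\Pi\circ(\xi*),
\]
and they are entire in $x$. By homogeneity, $\tilde\Pi_V(x,w)=\Pi_V(q,w^mt)\circ w^{-\deg}$ satisfies
\begin{equation}\label{e:ode}
d_x\tilde\Pi=-w\,\tilde\Pi\circ\Big(h*\frac{dq}q+\xi*\frac{dt}t\Big),\qquad
\partial_w\tilde\Pi=-\tilde\Pi\circ\Big(m\,\xi*{}+\frac{\deg}w\Big).
\end{equation}
For $V\neq0$ put
\[
g_x(V)=\lim_{w\to+\infty}w^{-1}\log\|\tilde\Pi_V(x,w)\|,
\]
and let $g_x(0)=-\infty$. The subspaces $F_x^c=\{V:g_x(V)<c\}$ form the \emph{Stokes filtration}.

A direct sum decomposition \emph{splits} such a function if the function is constant on the nonzero vectors of each summand and takes the maximum on sums. These constants, with multiplicities, are its \emph{exponents}. Any two split functions have a common splitting, as do any two flags.

Write $x^\theta=x+(0,m\ii\theta)$, and let $u$ run over the distinct eigenvalues of $m\,\xi*$ at $x$. Call $\theta_0$ \emph{admissible} if the numbers $\re(e^{\ii\theta_0}u)$ are distinct. Let $\Delta\subset\C^2$ be the proper analytic subset where the number of distinct eigenvalues drops.

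\begin{lemma}\label{l:split}
The limit $g_x$ exists and has the following properties.
\begin{itemize}
\item[(a)] It is locally Lipschitz in $x$, uniformly in $V\ne0$. Along a path with $t$ fixed it varies by at most $\int\varrho\,|dq/q|$, where $\varrho$ is the spectral radius of $h*$.
\item[(b)] For admissible $\theta_0$ there is a unique decomposition $H(E)=\bigoplus_uH_u$ which splits $g_{x^\theta}$ for all $\theta\in[\theta_0,\theta_0+\pi]$, with exponent $-\re(e^{\ii\theta}u)$ on $H_u$. The dimension of $H_u$ is the multiplicity of $u$. The decomposition is locally constant for $x\notin\Delta$.
\item[(c)] $\chi(H_{u'},H_u)=0$ if $\re(e^{\ii\theta_0}u')<\re(e^{\ii\theta_0}u)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a closed $w$-sector of opening less than $\pi$. By \cite[\S12]{Wa}, a gauge transformation which is bounded with bounded inverse puts the second equation of \eqref{e:ode} in block diagonal form. The blocks are $u+(\text{nilpotent})+O(w^{-1})$. Every nonzero solution of such a block has size $|e^{-uw}|e^{o(|w|)}$. This gives the limit, and a splitting on any shorter interval of directions.

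Part (a) is Gronwall's inequality for the first equation. For the sharper bound, note that $g_x$ does not depend on the norm. Near each point we may therefore use a norm with $\|h*\|\le\varrho+\varepsilon$.

For (b), take a splitting on $[\theta_0+\varepsilon,\theta_0+\pi-\varepsilon]$. The exponents stay distinct on the two remaining intervals, so the splitting persists there by continuity. The exponents have opposite orders at the two ends. Hence $H_u$ is the intersection of a step of one end filtration with a step of the other. This gives uniqueness, and with (a) it gives local constancy.

For (c), the unitarity of $L_E$ shows that the Poincar\'e pairing of $\tilde\Pi_V(x,w)$ with $\tilde\Pi_{V'}(x,e^{\pi\ii}w)$ is
\[
\pm w^{-\dim E}\int_EV'^\vee\,V\,e^{m\pi\ii\xi}\,\Gamma_E\Gamma_E^\vee .
\]
For $V\in H_u$ and $V'\in H_{u'}$ this decays exponentially along $\arg w=\theta_0$, so it is zero. The class $c_1(E)-m\xi=c_1(X)|_E$ comes from $\bar X$. It therefore commutes with $L_E$ and preserves $H_u$. So we may replace $m\xi$ by $c_1(E)$ in the integral.
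\end{proof}

\begin{theorem}[Integral Stokes decompositions]\label{t:stokes}
If $f$ is of finite type, every decomposition in Lemma~\ref{l:split}(b) satisfies
\[
K(E)=\bigoplus\nolimits_u\big(K(E)\cap H_u\big).
\]
\end{theorem}

\subsection{Estimates near $q=0$}

Consider the $m$ integers $k$ with $-m\pi<\arg t-2\pi k\le m\pi$. The projective bundle theorem gives a semiorthogonal decomposition into unimodular lattices,
\begin{equation}\label{e:orlov}
K(E)=\bigoplus\nolimits_ke^{2\pi\ii k\xi}K(Z).
\end{equation}
Let $g_t^0$ be the function split by it, with exponents $-m\re\,(e^{-2\pi\ii k}t)^{1/m}$. Put
\[
\delta=|t|^{1/m}|q|^{1/\nu},\qquad \delta'=|t'|^{1/m}|q'|^{1/\nu'}.
\]
For $v\in H(Z)$ and $\gamma\in H(E)$ put
\[
M_v(\gamma)=\int_Zv\,\Gamma_Z\prod\Gamma(\lambda+n_l)\;q^{-h}I(\gamma).
\]

\begin{lemma}\label{l:cusp}
\begin{itemize}
\item[(a)] For $|q|\le1$ we have $|g_x-g^0_t|\le C\delta$, with $C$ constant.
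\item[(b)] For small $|q|$ and $\re\lambda>0$, the series $M_v$ converges and equals
$\int_0^\infty t^\lambda\,\Pi_v\,dt/t$.
\end{itemize}
\end{lemma}

\begin{proof}
Step 1. We show that $\varrho\le C\delta$. By homogeneity we may take $t=1$. By Proposition~\ref{p:R}(c), an eigenvalue of $h*$ on $E$, viewed as a Puiseux series in $q$, is an eigenvalue of $h*$ on $N$. Here $\lambda$ is specialized to an eigenvalue of $\xi*$, which has nonnegative valuation.

On $N$, the coefficient of $q^d$ in $h*$ has total degree one and $\lambda$-degree at most $\nu d$. So it raises the degree in $H(Z)$ by at least $1-\nu d$. After conjugation by $q^{\deg/\nu}$, every entry has valuation at least $1/\nu$. The same is then true of the eigenvalues.

\smallskip
Step 2. Since $\Gamma_E=\Gamma_N|_{\lambda=\xi}$, the identity $\F I=L_E$ reads, coefficientwise in $q$,
\begin{equation}\label{e:MB}
\Pi_v=\sum_{k\ge0}\operatorname*{Res}_{\lambda=-k}t^{-\lambda}M_v
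=\frac1{2\pi\ii}\int_{\re\lambda=c}t^{-\lambda}M_v\,d\lambda
\qquad(t>0,\ c>0).
\end{equation}
Let $\Pi^0_v$ be the value of $\Pi_{q^hv}$ at $q=0$. Taking $c=t^{1/m}$ and using Stirling's formula, we see that its growth rate is at most $-mt^{1/m}$ for $t>0$.

At $q=0$ we have the quantum relation $e(\xi)=t$. So $-mt^{1/m}$ is the smallest exponent, with multiplicity $\dim H(Z)$. Thus $H(Z)$ is the corresponding summand in every sectorial splitting which includes the positive axis. It follows that $\Pi_v^0$ has growth rate $-m\re t^{1/m}$ for $|\arg t|<m\pi$. By continuity this also holds for $|\arg t|=m\pi$.

\smallskip
Step 3. Let $|t|=1$ and $w\ge2$. Write $\tilde\Pi_{q^hv}=\tilde\Pi^0_v\circ G$, where $G=\sum q^dG_d$ is determined by
\[
q\partial_qG=w\big(hG-G\circ(h*)\big),\qquad G_0=1.
\]
Since $\operatorname{ad}h$ is nilpotent, the recursion for $G_d$ gives $\|G_d\|\le w^{Ad}$ for a constant $A$. So $G$ is bounded for $|q|\le w^{-A-1}$.

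Let $\mathsf d$ be the grading of $H(E)=\bigoplus_{l<m}\xi^lH(Z)$ by the degree in $H(Z)$. It is raised by $h$. So for small $\eta>0$ and $|q|\le1$,
\[
\big\|\,|q|^{\eta\mathsf d}(h*)|q|^{-\eta\mathsf d}\big\|\le C|q|^\eta .
\]
Apply Gronwall's inequality to $q^{-wh}G\,|q|^{-\eta\mathsf d}$ along a radius, starting at $|q|=w^{-A-1}$. We obtain
\begin{equation}\label{e:G}
\|G\|\le w^{A'}\exp(C|q|^\eta w)\qquad(|q|\le1).
\end{equation}
Hence $\Pi_{q^hv}$ decays exponentially in $t^{1/m}$ as $t\to+\infty$, uniformly for small $|q|$. Its Mellin transform can be computed termwise from \eqref{e:MB}. This proves (b).

\smallskip
Step 4. By Step 2 and \eqref{e:G},
\[
\limsup_{q\to0}g_x(v)\le-m\re t^{1/m}\qquad(|\arg t|\le m\pi).
\]
Integrating the bound of Step 1 along a radius gives $g_x(v)\le-m\re t^{1/m}+C\delta$. Since
\begin{equation}\label{e:mon}
\Pi_{e^{2\pi\ii\xi}V}(q,e^{2\pi\ii}t)=\Pi_V(q,t),
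\end{equation}
we get $g_x\le g_t^0+C\delta$.

The trace of $\xi*$ vanishes, because it has degree one and $m\ge2$. So the exponents of $g_x$ sum to zero, as do those of $g_t^0$. In a basis splitting both functions, the upper bound now gives
\[
g_x\ge g_t^0-C\delta\dim H(E).\qedhere
\]
\end{proof}

\subsection{The maximum principle}

\begin{lemma}\label{l:max}
Assume \eqref{e:ft}. Let $D:\C^2\to\R$ be continuous, plurisubharmonic off $\Delta$, and periodic under a full lattice in $\ii\R^2$. Suppose that $D(q,w^mt)=wD(q,t)$ for $w>0$, and that
\[
D\le C\delta\quad\text{for }|q|\le1,\qquad D\le C\delta'\quad\text{for }|q|\ge1 .
\]
Then $D\le0$.
\end{lemma}

\begin{proof}
By removal of singularities, $D$ is plurisubharmonic on $\C^2$. Its supremum $\bar D$ over imaginary translations is therefore a convex function of $(\log|q|,\log|t|)$.

We have $\bar D\le C$ on the rays through $v_1=(-\nu,m)$ and $v_2=(\nu',m-\nu')$. So $\bar D\le C$ on the cone which they span. By \eqref{e:ft}, the interior of this cone contains the upward vector
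\[
\nu'v_1+\nu v_2=(0,\ m\nu+m\nu'-\nu\nu').
\]
Hence $wD(q,t)\le C$ for all large $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stokes}]
Choose $b$ so that $bh$ is integral. Translation of $x$ by $2\pi\ii(b\Z\times\Z)$ acts on $V$ by tensoring with a line bundle. This preserves $K(E)$ and $\chi$, so the two functions below are periodic. They are homogeneous because $g_x$ is.

\smallskip
Step 1. Rationality. Let $\sigma\in\operatorname{Aut}(\C)$ act on $H(E)=K(E)\otimes\C$, and put
\[
D_1(x)=\sup_{V\ne0}\big(g_x(\sigma V)-g_x(V)\big).
\]
This is continuous by Lemma~\ref{l:split}(a).

Near a point off $\Delta$, take an admissible $\theta_0\in(-\pi,0)$. Lemma~\ref{l:split}(b) gives a fixed basis $V_a$ which splits $g_x$, with $g_x(V_a)=-\re u_a(x)$. Write $\sigma V_a=\sum_ks_{ak}V_k$. Then
\[
D_1=\max_{s_{ak}\ne0}\re(u_a-u_k),
\]
which is plurisubharmonic.

The function $g_t^0$ is invariant under $\sigma$. So Lemma~\ref{l:cusp}(a) gives $D_1\le2C\delta$ for $|q|\le1$. The same lemma for $Z'$ gives the other bound. By Lemma~\ref{l:max}, $D_1\le0$. Every $F_x^c$ is thus stable under $\operatorname{Aut}(\C)$, and hence is rational. The $H_u$ are rational too, being intersections of such spaces.

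\smallskip
Step 2. Unimodularity. For a rational subspace $F$, let $\operatorname{disc}F$ be the absolute value of the determinant of $\chi$ on $F\cap K(E)$. By Lemma~\ref{l:split}(c), it is a positive integer whenever $F$ is a sum of some of the $H_u$. It equals $1$ for $F=0$ and $F=H(E)$. Put
\[
D_2(x)=\int_{\R}\log\operatorname{disc}F_x^c\,dc\ \ge0 .
\]

The integrand is locally constant on the set of pairs $(x,c)$ for which $c$ is not an exponent. Modulo periods this set is semialgebraic, so it has finitely many components. The integrand is therefore bounded, and $D_2$ is continuous.

Let $|q|\le1$, and let $c$ be farther than $C\delta$ from each exponent of $g_t^0$. Then $F_x^c$ is a sum of blocks of \eqref{e:orlov}, so its discriminant is $1$. Hence $D_2\le C'\delta$. The bound for $|q|\ge1$ follows in the same way.

It remains to check plurisubharmonicity. Fix a local decomposition $\bigoplus H_u$ as in Step 1. For a set $A$ of eigenvalues put
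\[
H_A=\bigoplus_{u\in A}H_u,\qquad K_A=K(E)\cap H_A,\qquad
Q_A=K_A\Big/\bigoplus_{u\in A}K_{\{u\}} .
\]
Since $\chi$ is block triangular,
\[
\log\operatorname{disc}H_A=\sum_{u\in A}\log\operatorname{disc}H_u-2\log|Q_A| .
\]
The $Q_A$ are subgroups of one finite group. They satisfy $Q_A\cap Q_B=Q_{A\cap B}$ and $Q_A+Q_B\subset Q_{A\cup B}$. So $A\mapsto\log\operatorname{disc}H_A$ is submodular, and it vanishes on the empty set and the full set. By Lov\'asz's theorem \cite{Lo}, its extension
\[
(a_u)\longmapsto\int_\R\log\operatorname{disc}H_{\{u:\,a_u>c\}}\,dc
\]
is convex. The function $D_2$ is obtained by substituting the pluriharmonic functions $a_u=\re u$. So $D_2$ is plurisubharmonic off $\Delta$.

Lemma~\ref{l:max} gives $D_2=0$. Every $F_x^c\cap K(E)$ is therefore unimodular.

\smallskip
Step 3. Apply this to the filtration at $x^{\theta_0}$. By Lemma~\ref{l:split}(c), a step $H_A$ has the sum of the remaining $H_u$ as a one-sided orthogonal complement. Since $K_A$ is unimodular, the projection onto $H_A$ along this complement is integral. Differences of these projections are the projections onto the $H_u$.
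\end{proof}

\section{Analytic continuation}\label{s:cont}

In this section we prove Theorem~\ref{t:main}. Let $\Sigma$ be the set of $q\in\C^\times$ at which $\det(\xi*)$ vanishes, for $t=1$ and some choice of $q^{1/b}$. It is finite, since the determinant is nonzero at $q=0$. Fix a path as in the theorem.

\subsection{The local model}

Fix $\log q$. Let $F_\theta$ be the space $F_x^0$ of decaying solutions at $t=e^{\ii\theta}$. For $V\in F_\theta$ put
\[
M(V,\theta)=\int_0^{e^{\ii\theta}\infty}t^\lambda\,\Pi_V\,\frac{dt}t .
\]
This converges for $\re\lambda>0$, uniformly for nearby $q$. Expanding at $t=0$ extends it meromorphically in $\lambda$, with poles of bounded order at $0,-1,-2,\dots$. Let $\mathcal M_q$ be the $\Z[y^{\pm1}]$-module of germs generated by all $M(V,\theta)$ with $V\in F_\theta\cap K(E)$.

\begin{lemma}\label{l:mellin}
The modules $\mathcal M_q$ are locally constant for $q\notin\Sigma$. For small $|q|$ they are generated by the $M_v$ with $v\in K(Z)$. For large $|q|$ they are generated by the $q^{-\lambda}M'_{v'}$ with $v'\in K(Z')$.
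\end{lemma}

\begin{proof}
Let $\theta_1\le\theta\le\theta_1+\pi$. In the $w$-plane this interval has length $\pi/m<\pi$. So one decomposition $\bigoplus H_u$ splits all the corresponding filtrations. By Theorem~\ref{t:stokes}, an integral vector in $F_\theta$ is a sum of integral vectors lying in summands $H_u\subset F_\theta$.

Each such summand continues to decay as $\theta$ moves to at least one of the two endpoints. We may rotate the contour to that endpoint. Also, \eqref{e:mon} gives
\[
M(e^{2\pi\ii\xi}V,\theta+2\pi)=yM(V,\theta).
\]
So for any $\theta_1$, the two directions $\theta_1$ and $\theta_1+\pi$ suffice to generate $\mathcal M_q$.

At $q_0\notin\Sigma$ we can choose $\theta_1$ so that no exponent vanishes in either direction. Then $F_{\theta_1}$ and $F_{\theta_1+\pi}$ are constant near $q_0$. This proves the first claim.

For a fixed general $\theta$ and small $|q|$, Lemma~\ref{l:cusp}(a) gives
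\[
F_\theta\cap K(E)=\bigoplus_{|\theta-2\pi k|<m\pi/2}e^{2\pi\ii k\xi}K(Z).
\]
Rotating the contour and using Lemma~\ref{l:cusp}(b), we get $M(e^{2\pi\ii k\xi}v,\theta)=y^kM_v$. The last claim follows in the same way, since $t^\lambda=q^{-\lambda}t'^\lambda$.
\end{proof}

For $\gamma\in H(E)[t]$ put $\cI(\gamma)=q^{-h}I(\gamma)/\Gamma_N^\vee$, and define $\cI'$ in the same way. Proposition~\ref{p:R}(b) gives
\begin{equation}\label{e:cI}
\cI(t\gamma)(\lambda)=(-1)^m\cI(\gamma)(\lambda+1),\qquad
\cI(\gamma)(\xi)=q^{-h}\gamma|_{t=0}/\Gamma_E^\vee .
\end{equation}

\begin{proposition}\label{p:local}
The series $\cI(\gamma)$ converges for small $|q|$ and continues along the path as an entire function of $\lambda$. There is a $\Z[y^{\pm1}]$-linear map
\[
\Phi_N:K(Z)[y^{\pm1}]\to K(Z')[y^{\pm1}]
\]
such that, after continuation,
\[
\Phi_N\,\cI(\gamma)=q^{-\lambda}\cI'(\gamma).
\]
Moreover $(\Phi_Nu)(\xi)=u(\xi)$ for every $u\in H(Z)[[\lambda]]$.
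\end{proposition}

\begin{proof}
By \eqref{e:cI} we may take $\gamma\in H(E)$. Put $\mathsf e=\prod(1-y^{-1}e^{-2\pi\ii n_l})$, which lies in $K(Z)[y^{\pm1}]$. The reflection formula for the Gamma function gives
\[
M_v\big(e^{\pi\ii c_1(X)}\gamma\big)
=(2\pi\ii)^{\dim X}y^{-m/2}\,\chi_Z\big(v^\vee,\cI(\gamma)/\mathsf e\big).
\]
The scalar factor and the class $c_1(X)|_E$ are the same on both sides of the flop.

Since $\chi_Z$ is unimodular, Lemma~\ref{l:mellin} gives the continuation of $\cI(\gamma)$. It also gives an integral map $\Phi_c$ such that
\[
\Phi_c(\cI(\gamma)/\mathsf e)=q^{-\lambda}\cI'(\gamma)/\mathsf e'.
\]
Each coefficient of the series $\cI(\gamma)$ is entire in $\lambda$. So its polar parts at the integers vanish for small $|q|$, and hence along the whole path.

Put $\Phi_N=\mathsf e'\Phi_c\mathsf e^{-1}$. Its entries lie in $\Z[y^{\pm1},(1-y)^{-1}]$, because $\mathsf e-(1-y^{-1})^m$ is nilpotent. The function $\Phi_N\cI(\gamma)$ is regular at $\lambda=0$ for large $|q|$, hence also for small $|q|$.

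For $a\in H(Z)$, the coefficient of $q^0(\log q)^0$ in $\cI(a)$ is $a/\Gamma_N^\vee$. These classes generate $H(Z)[[\lambda]]$. So $\Phi_N$ has no pole at $y=1$, and its entries lie in $\Z[y^{\pm1}]$.

By \eqref{e:cI} and $h+h'=\xi$, the last assertion holds for $u=\cI(a)$. Taking the same coefficients proves it for all $u$.
\end{proof}

\subsection{Gluing}

Define $\bar\Phi:H(X)\to H(X')$ by
\[
\bar\Phi\,\rho(\alpha,u)=\rho'(\alpha,\Phi_Nu).
\]
This is well defined by Proposition~\ref{p:local} and Lemma~\ref{l:rho}(b). It maps $K(X)$ into $K(X')$ by Lemma~\ref{l:rho}(a) and (d).

We have $\rho'(\phi^*h,\lambda-h')=-h'$. Together with Lemma~\ref{l:rho}(c), this gives
\begin{align*}
q^{-h}I_X(\alpha,\gamma)/\Gamma_X^\vee
&=\rho\big(q^{-\phi^*h}\alpha/\Gamma_\circ^\vee,\ \cI(\gamma)\big),\\
q'^{\,-h'}I_{X'}(\alpha,\gamma)/\Gamma_{X'}^\vee
&=\rho'\big(q^{-\phi^*h}\alpha/\Gamma_\circ^\vee,\ q^{-\lambda}\cI'(\gamma)\big).
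\end{align*}
So $\bar\Phi$ takes the continuation of the first function to the second.

The reversed path gives an integral map in the other direction. The values of these functions span $H(X)$ and $H(X')$, so the two maps are inverse to each other. Thus
\[
\Phi(V)=\bar\Phi(V^\vee)^\vee
\]
is an isomorphism $K(X)\to K(X')$. The same spanning property shows that it is linear over $H(\bar X)$. In particular it commutes with $c_1$.

\subsection{Products and pairings}\label{s:end}

We now restore $z$. Put
\[
U(z)=\Psi_{X'}\Phi\Psi_X^{-1}=z^{-\deg}\Gamma_{X'}\Phi\Gamma_X^{-1}z^{\deg}.
\]
By homogeneity, the identity just proved becomes
\begin{equation}\label{e:U}
U\,q^{h/z}I_X=q'^{\,h'/z}I_{X'} .
\end{equation}

At $z=1$, the operator $L_X-1$ strictly raises degree, while $R_Xs$ does not raise it. So $I_Xs=L_X(R_Xs)$ is a block triangular factorization. The entries of its factors are rational functions of the entries of $I_Xs$, regular at $q=0$. Hence $L_X$ and $R_X=L_X^{-1}I_X$ converge and continue meromorphically. So does $*$, since $R_X|_{z=0}$ is a ring homomorphism and $R_Xs$ is invertible.

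By \eqref{e:IX} and \eqref{e:U}, we have $\Theta R_X=R_{X'}$. Therefore
\[
\Theta=(R_{X'}s)(R_Xs)^{-1}
\]
is polynomial in $z$, and by symmetry so is its inverse. Both $R_X|_{z=0}$ and $R_{X'}|_{z=0}$ are homomorphisms from $\mathcal A$. So $\Theta_0=\Theta|_{z=0}$ is a ring isomorphism.

For the pairings, write $A=U(-z)^{T}U(z)=\sum A_kz^k$, where $A_k$ has degree $-k$. Since $\cJ_X$ and $\cJ_{X'}$ are unitary,
\[
\cJ_X^{-1}A\,\cJ_X=\Theta(-z)^T\Theta(z)
\]
is polynomial in $z$. Continue this back to $q=0$ and take the terms of order $q^0$. We find that $q^{-h/z}Aq^{h/z}$ is polynomial in $z$. Hence $A_k=0$ for $k<0$, and $(\operatorname{ad}h)^{k+1}A_k=0$ for $k\ge0$.

Since $A$ commutes with $H(\bar X)$, we may replace $h$ here by an ample class. By hard Lefschetz, $(\operatorname{ad}h)^{2k}$ is injective on endomorphisms of degree $-k$. As $k+1\le2k$ for $k\ge1$, we get $A=A_0$, and $A_0$ commutes with $h$. The polynomial $L_X^{-1}A_0L_X=A_0+O(z^{-1})$ must then equal $A_0$. Thus
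\[
(a,A_0a')=(\Theta_0a,\Theta_0a')=(\Theta_0(a*a'),1)=(a*a',A_01).
\]
Since $A_01$ is a multiple of $1$, this shows that $A_0$ is a scalar. Take $a'=1$ and let $a$ be the top power of an ample class on $\bar X$. This gives $A_0=1$.

So $U$ and $\Theta$ preserve the pairings. The formula for $\chi$ in the Conventions then shows that $\Phi$ preserves the Euler forms. Theorem~\ref{t:main} is proved. \qed

\begin{remark}\label{r:ord}
Suppose that $f$ is ordinary. For $a\in H(X)$ write $a|_Z=P_a(h)$, where $P_a$ is a polynomial over $H(S)$ of degree less than $m$. For $l<m$, homogeneity and Proposition~\ref{p:R}(b) give $R(h^l)=h^l$ and $R'(h^l)=(\lambda-h')^l$. Hence $R_Xs=\mathrm{id}$ and
\[
\Theta a=\rho'\big(\phi^*a,P_a(\lambda-h')\big).
\]
The term $\partial u$ in the formula for $\rho'$ has degree at most $m-2$ in $\xi$, so it is killed by $p'_*$. Thus $\Theta=\phi'_*\phi^*$, and Theorem~\ref{t:main} contains the invariance of the corrected product proved in \cite{LLW1}.
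\end{remark}

\end{document}
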